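\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1}\ \ }{\hfill$\Box$\bigskip}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Negative eigenvalues and clique structure in graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be the adjacency matrix of a graph $G$ and $\mu_1\geq\dots\geq\mu_n$ its eigenvalues. Write $b(G)$ for the squared Frobenius distance from $A$ to the nearest sum of all-ones principal blocks. We show that, for an absolute constant $C$,
\[
\sum_{\mu_k<0}\mu_k^2\leq b(G)\leq C\sum_{\mu_k<0}\left(\mu_k^2+\mu_k^4\right).
\]
In particular, a graph with $\mu_n\geq-\lambda$ is within $O(\lambda^4n)$ edge changes of a graph in which the neighborhood of each vertex is covered by $O(\lambda)$ cliques. This order is best possible.

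The upper bound comes from a stability theorem with linear error and no dependence on the dimension: every positive semidefinite matrix $X$ is within $C\|X\circ X-X\|$ of a sum of all-ones principal blocks.

We also show that a graph with $\mu_n\geq-\lambda$ is within $O(\lambda^2n^{3/2})$ edge changes of a disjoint union of cliques.
\end{abstract}

\section{Introduction}

Graphs have vertex set $[n]$, adjacency matrix $A$ and eigenvalues $\mu_1\geq\dots\geq\mu_n$. We write $\|\cdot\|$ for the Euclidean norm of a vector, matrix or tensor, $\|\cdot\|_{\op}$ for the operator norm, $\circ$ for the entrywise product, and $\preceq$ for the positive semidefinite order. All matrices are real, and $^*$ denotes the transpose. For $S\subset[n]$, set $J_S=\one_S\one_S^*$. The letters $C$ and $c$ stand for positive absolute constants that may change from line to line. For standard matrix theory see \cite{HoJo}.

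Nikiforov \cite{Nik} related the spectrum of a graph to the number of edge changes needed to make it regular. He also showed that if $G$ is highly irregular, then $G$ or its complement has a large negative eigenvalue. The complement cannot be left out, since a disjoint union of cliques of different orders is irregular and has $\mu_n=-1$. This leads to a basic question: what does a graph look like when its own negative eigenvalues are small, and how many edge changes separate it from that structure?

For $\mu_n\geq-2$ the answer is the classification of Cameron, Goethals, Seidel and Shult \cite{CGSS}. For $\mu_n\geq-\lambda$, Hoffman \cite{Hof} and Kim, Koolen and Yang \cite{KKY} showed that $G$ is approximately a union of cliques with boundedly many through each vertex. Their proofs use Ramsey's theorem and give nothing when $\lambda$ is a power of the degree. Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} obtained polynomial bounds. They proved that if $\lambda\leq n^{\gamma}$, then $G$ is within $o(n^2)$ changes of a disjoint union of cliques for $\gamma<1/4$, and within $n^{2-\alpha(\gamma)}$ changes for $\gamma<1/6$. In graphs of average degree $d$ with $\lambda\leq d^{\gamma}$ and $\gamma<1/10$ they found a clique of order $d^{1-4\gamma}$. Yip \cite{Yip} showed that a graph at distance $\Omega(n^2)$ from every disjoint union of cliques has a cut exceeding half its edges by $\Omega(n^{5/4})$, and so $\lambda=\Omega(n^{1/4})$. Related recent results appear in \cite{JTY,MC}, and for strongly regular graphs in \cite{LWYC}.

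In this note we determine the order of the error in the clique description, for graphs of any density. Set
\[
b(G)=\min\Big\|A-\sum_jJ_{S_j}\Big\|^2,\qquad
q(G)=\sum_{\mu_k<0}\left(\mu_k^2+\mu_k^4\right),
\]
the minimum being over all finite families of vertex sets. We prove that every graph satisfies
\begin{equation}
\sum_{\mu_k<0}\mu_k^2\leq b(G)\leq Cq(G).\label{main1}
\end{equation}
In particular, if $\mu_n\geq-\lambda$, where $\lambda\geq1$, there is a family of sets, at most $C\lambda$ through each vertex, with the following property. Apart from $C\lambda^4n$ exceptional pairs, two vertices lie in exactly one common set if they are adjacent, and in none otherwise. The bound $C\lambda^4n$ is tight up to the constant, however large $n$ is compared with $\lambda$.

We deduce (\ref{main1}) from a result about matrices. A positive semidefinite $(0,1)$-matrix is a sum of disjoint blocks $J_S$. Our main theorem is a stable form of this fact in which the blocks may overlap.

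\begin{theorem}\label{thmain}
For every positive semidefinite $n\times n$ matrix $X=(x_{ij})$ there are sets $S_1,\dots,S_r\subset[n]$ such that
\[
\Big\|X-\sum_jJ_{S_j}\Big\|^2+\sum_{j\neq l}|S_j\cap S_l|^2\leq C\|X\circ X-X\|^2,
\]
and each $i\in[n]$ belongs to at most $Cx_{ii}$ of the sets.
\end{theorem}

There is no assumption on the rank, the sparsity or the size of the entries. The point of the theorem is that the error is linear in $\|X\circ X-X\|$, however large $\|X\|$ may be. The matrices $(1+\delta)J_{[n]}$ show that no better dependence is possible.

We also prove that every graph can be turned into a disjoint union of cliques by changing at most
\begin{equation}
Cn\sqrt{q(G)}\label{main2}
\end{equation}
edges. For $\mu_n\geq-n^{\gamma}$ this is $O(n^{3/2+2\gamma})$, which sharpens the two closeness theorems of \cite{JMTZ} quoted above.

Several ideas in the proof have earlier sources. Entrywise powers of positive semidefinite matrices were applied to these problems in \cite{RST,JMTZ}, and a symmetry of triples is also exploited in \cite{MC}. The link between associativity and orthogonal decompositions of tensors is the subject of \cite{BDHR}. The operator inequality in the proof of Lemma \ref{lescale} is modeled on one of Lin, Kim and Hsieh \cite{LKH} for quantum entropy.

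Section \ref{TE} introduces three tensors associated with $X$. In Section \ref{ONE} we find one approximate block, and in Section \ref{ALL} we find all of them and prove Theorem \ref{thmain}. Section \ref{GR} contains the proofs of (\ref{main1}) and (\ref{main2}) and the examples showing tightness.

\section{\label{TE}The tensors of a Gram matrix}

Let $X$ be the Gram matrix of vectors $v_1,\dots,v_n$ spanning a Euclidean space $H$. Set
\[
D=\|X\circ X-X\|,\qquad\psi_p=\sum_iv_i^{\otimes p}\quad(p=2,3,4).
\]
Since $\|\psi_p\|^2=\sum_{i,j}x_{ij}^p$, we have
\begin{equation}
D^2=\|\psi_4\|^2-2\|\psi_3\|^2+\|\psi_2\|^2.\label{D}
\end{equation}
We identify tensors with multilinear forms, and elements of $H\otimes H$ with matrices. Let $V$ and $V_2$ be the matrices with columns $v_i$ and $v_i\otimes v_i$. Viewed as linear maps, $\psi_2,\psi_3,\psi_4$ are
\[
B=VV^*,\qquad T=V_2V^*,\qquad\Psi=V_2V_2^*.
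\]
Write $T_x$ for the symmetric matrix $Tx$, and note that $T^*(x\otimes y)=T_xy$.

Let $T=\Delta M$ be the polar decomposition. Thus $M=(T^*T)^{1/2}$, and $\Delta$ is isometric on the range $H_0$ of $M$ and vanishes on $H_0^\perp$. The range of $\Delta$ consists of symmetric matrices, $\|T_x\|=\|Mx\|$, and by symmetry $T\in H_0^{\otimes3}$. Set $\Theta=\Delta M\Delta^*$. As a form,
\begin{equation}
\Theta(x,y,z,w)=T(\Delta^*(x\otimes y),z,w),\label{theta}
\end{equation}
that is, $\Theta=(\Delta\otimes I\otimes I)T$.

\begin{lemma}\label{lepolar}
$\|B-M\|^2+\|\Psi-\Theta\|^2\leq D^2$.
\end{lemma}

\begin{proof}
Let $T=\sum_a\ell_aw_au_a^*$ be a singular value decomposition, so that $M=\sum_a\ell_au_au_a^*$ and $\Theta=\sum_a\ell_aw_aw_a^*$. We have
\[
2\ell_a=2\langle V_2^*w_a,V^*u_a\rangle\leq\langle w_a,\Psi w_a\rangle+\langle u_a,Bu_a\rangle.
\]
Multiplying by $\ell_a$ and summing gives $\langle\Psi,\Theta\rangle+\langle B,M\rangle\geq2\|T\|^2$. Since $\|M\|=\|\Theta\|=\|T\|$, the assertion follows from (\ref{D}).
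\end{proof}

From now on $(u_a)$ is an orthonormal basis of $H_0$ with $Mu_a=\ell_au_a$, and $t_{abc}=T(u_a,u_b,u_c)$. For $s,t>0$, set
\[
h(s,t)=\frac{s^2-t^2}{s^2+t^2}=\tanh(\log s-\log t),
\]
and let $\widetilde T$ be the tensor with coordinates $h(\ell_a,\ell_b)t_{abc}$. The next lemma says that $T$ hardly connects eigenvalues of different magnitude.

\begin{lemma}\label{lescale}
$\|\widetilde T\|\leq21D$.
\end{lemma}

\begin{proof}
For $k=1,2,3$, define an isometry $U_k:H_0^{\otimes2}\to H^{\otimes3}$ by letting $U_k(x\otimes y)$ have $y$ in position $k$ and $\Delta x$ in the other two positions. For $k\neq l$,
\[
\langle U_k(u_a\otimes u_b),U_l(u_c\otimes u_d)\rangle=\frac1{\ell_a\ell_c}\sum_ft_{adf}t_{cbf}.
\]
Let $R$ multiply $u_a\otimes u_b$ by $\ell_a/\ell_b$. By the symmetry of $T$, the matrix of $RU_k^*U_lR$ arises from that of $U_k^*U_l$ by interchanging $a$ with $b$ and $c$ with $d$. Hence $\|RU_k^*U_lR\|_{\op}\leq1$.

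Set $\Gamma=R^2(I+R^2)^{-1}$ and $F_k=U_k\Gamma U_k^*$. Since $\Gamma^{1/2}=R(I-\Gamma)^{1/2}$, for all $x,y\in H_0^{\otimes2}$ we have
\begin{align*}
\|U_k\Gamma^{1/2}x+U_l\Gamma^{1/2}y\|^2
&\leq\langle x,\Gamma x\rangle+\langle y,\Gamma y\rangle+2\|(I-\Gamma)^{1/2}x\|\,\|(I-\Gamma)^{1/2}y\|\\
&\leq\|x\|^2+\|y\|^2.
\end{align*}
So the block row $(U_k\Gamma^{1/2},U_l\Gamma^{1/2})$ is a contraction, and
\begin{equation}
0\preceq I-F_k-F_l\preceq I\qquad(k\neq l).\label{mono}
\end{equation}

Let all these operators act as the identity on one additional last factor. Set $Z=2\Gamma-I$ and $a=\|\widetilde T\|$. Then $\|Z\|_{\op}\leq1$, $ZT=\widetilde T$, and $\langle T,ZT\rangle=0$ because $h$ is antisymmetric. The tensor $U_kT$ is $\Theta$ with its positions permuted, and $\Psi$ is symmetric, so $\|U_kT-\Psi\|\leq D$ by Lemma \ref{lepolar}. Thus $\xi=U_k^*\Psi$ satisfies $\|\xi-T\|\leq D$ and $\|\xi\|^2\geq\|\Psi\|^2-D^2$. Therefore
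\[
\langle\Psi,F_k\Psi\rangle=\tfrac12\|\xi\|^2+\tfrac12\langle\xi,Z\xi\rangle\geq\tfrac12\|\Psi\|^2-D^2-aD,
\]
and (\ref{mono}) gives $\|(I-F_k-F_l)\Psi\|^2\leq2D^2+2aD$. Now
\[
I-2F_1=(I-F_1-F_2)+(I-F_1-F_3)-(I-F_2-F_3)
\]
and $U_1^*(2F_1-I)=ZU_1^*$. Hence $a\leq D+3\sqrt{2D^2+2aD}$, which implies $a\leq21D$.
\end{proof}

\section{\label{ONE}Finding one block}

If $X$ has an isolated block $J_S$ of order $m$, the vectors $v_i$, $i\in S$, all equal one unit vector $x$, and $T(x,x,x)=m$ and $Mx=mx$. In this section we find a vector with approximately these properties whenever $D$ is small compared with $\|X\|$.

\subsection{Eigenvalues of one magnitude}

\begin{lemma}\label{leone}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $v_1,\dots,v_n\in\mathbb R^r$, $r\geq1$, let $m>0$, and let $Y$ be a linear map on $\mathbb R^r$. Suppose that $\|B\|_{\op}\leq m$, $\|T\|_{\op}\leq m$, and
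\[
\|T\|^2\geq(1-\delta)m^2r,\qquad\|\Psi\|^2\leq(1+\delta)m^2r,\qquad\|Y\|^2\leq\delta m^2r.
\]
Then some unit vector $x$ satisfies $T(x,x,x)\geq(1-\eta)m$ and $\|Yx\|\leq\eta m$.
\end{lemma}

\begin{proof}
Asymptotic notation refers to $\delta\to0$ and is uniform in all other data. Since $\|X\|^2=\|B\|^2\leq m^2r$ and $\|T\|^2\leq\|X\|\,\|\Psi\|$, we see from (\ref{D}) that
\begin{equation}
\|X\circ X-X\|^2=o(m^2r),\qquad\|X\|^2=(1+o(1))m^2r.\label{one0}
\end{equation}

Set $\tau=T/m$, and write $\tau_1,\dots,\tau_r$ for its slices in an orthonormal basis. Then $\sum_a\tau_a^2=\tau^*\tau\preceq I$. Consider the two symmetric operators
\[
\Phi=\tau\tau^*,\qquad L=\sum_a\tau_a\otimes\tau_a
\]
on $\mathbb R^r\otimes\mathbb R^r$. They act by $\Phi(x\otimes y)=\tau_{\tau_xy}$ and $L(x\otimes y)=\tau_x\tau_y$, and as $4$-tensors they differ only by a permutation of positions. Both are contractions; for $L$ this follows from $\sum_a\tau_a^2\preceq I$ and the Cauchy--Schwarz inequality. Also $\|L\|^2=\|\Phi\|^2\leq r$. From
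\[
m\|\tau\|^2=\langle\tau^*V_2,V\rangle\leq\langle\Psi,\Phi\rangle^{1/2}(mr)^{1/2}
\]
we obtain $\langle\Psi,\Phi\rangle\geq(1-\delta)^2mr$, and so $\|\Phi-\Psi/m\|^2=o(r)$. As $\Psi$ is symmetric, it follows that
\begin{equation}
\|L-\Phi\|^2=o(r),\qquad\langle L,\Phi\rangle=(1+o(1))r.\label{one1}
\end{equation}

Set $Z_i=\tau_{v_i}$ and $z_{ij}=Z_iv_j=Z_jv_i=\tau^*(v_i\otimes v_j)$. We shall show that some $z_{ij}$ is nearly the required vector. Since $B\preceq mI$,
\begin{align}
\sum_{i,j}\|\tau_{z_{ij}}-Z_iZ_j\|^2&\leq m^2\|\Phi-L\|^2=o(m^2r),\label{one2}\\
\sum_{i,j}m^{-2}\|Yz_{ij}\|^2&\leq\|Y\tau^*\|^2=o(m^2r).\label{one3}
\end{align}
Next, $\sum_i\|Z_i^2-Z_i\|^2=\|LV_2-\tau V\|^2$. Here
\[
\|LV_2\|^2=\langle L^2,\Psi\rangle\leq(1+o(1))mr,\quad\|\tau V\|^2\leq mr,\quad\langle LV_2,\tau V\rangle=m\langle L,\Phi\rangle.
\]
By (\ref{one1}) the sum is $o(mr)$, and hence
\begin{equation}
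\sum_{i,j}\|Z_jz_{ij}-z_{ij}\|^2=\sum_{i,j}\|Z_iz_{ij}-z_{ij}\|^2\leq m\sum_i\|Z_i^2-Z_i\|^2=o(m^2r).\label{one4}
\end{equation}
Finally, the matrix with entries $\|z_{ij}\|^2=\langle v_j,Z_i^2v_j\rangle$ is $N=V_2^*LV_2$. We have $\|N\|^2=\tr(L\Psi L\Psi)\leq\|\Psi\|^2$ and $\langle N,X\rangle=m^2\langle L,\Phi\rangle$. Therefore
\begin{equation}
\sum_{i,j}\left(\|z_{ij}\|^2-x_{ij}\right)^2=o(m^2r).\label{one5}
\end{equation}

If $t\notin[1/2,3/2]$, then $t^2\leq4(t^2-t)^2$. So, by (\ref{one0}), at least $(4/9-o(1))m^2r$ pairs $(i,j)$ have $x_{ij}\in[1/2,3/2]$. For one of these pairs, $(x_{ij}^2-x_{ij})^2$ and the corresponding terms in (\ref{one2})--(\ref{one5}) are all $o(1)$. Then $z=z_{ij}$ satisfies $\|z\|=1+o(1)$, $\|Yz\|=o(m)$, and
\[
\tau(z,z,z)=\langle Z_iz,Z_jz\rangle+o(1)=1+o(1).
\]
Taking $x=z/\|z\|$ completes the proof.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{thone}
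For every $\eta>0$ there is $\varepsilon>0$ with the following property. Let $X\neq0$ be positive semidefinite and let $Y$ be a linear map from $H$ to a Euclidean space. If $D\leq\varepsilon\|X\|$ and $\|Y\|\leq\varepsilon\|X\|$, then there are a unit vector $x\in H$ and $m>0$ such that
\[
T(x,x,x)\geq(1-\eta)m,\qquad\|Mx-mx\|\leq\eta m,\qquad\|Yx\|\leq\eta m.
\]
\end{theorem}

\begin{proof}
Note that $\|T\|^2=\langle X,X\circ X\rangle\geq(1-\varepsilon)\|X\|^2$. Set $\delta=\sqrt\varepsilon$, choose $s\in[0,1]$ uniformly at random, and let $m_k=2^{\delta(k+s)}$ for $k\in\mathbb Z$. Let $P_k$ be the spectral projection of $M$ for the interval $(m_{k-1},m_k]$, and let $r_k$ be its rank. Two eigenvalues $\ell_a,\ell_b$ fall in different intervals with probability at most $C|h(\ell_a,\ell_b)|/\delta$. By Lemma \ref{lescale} and the Cauchy--Schwarz inequality, we may fix $s$ so that
\[
\|T\|^2-\sum_k\|P_k^{\otimes3}T\|^2\leq C\delta^{-1}\|T\|\,\|\widetilde T\|\leq C\delta\|T\|^2.
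\]
Also $\|T\|^2\leq\sum_km_k^2r_k\leq4^\delta\|T\|^2$. The four quantities
\[
m_k^2r_k-\|P_k^{\otimes3}T\|^2,\quad\|P_k(B-M)P_k\|^2,\quad\|P_k^{\otimes4}(\Psi-\Theta)\|^2,\quad\|YP_k\|^2
\]
are nonnegative, and by Lemma \ref{lepolar} their total over all $k$ is at most $C\delta\|T\|^2$. Hence there is $k$ with $r_k\geq1$ for which each of them is at most $C\delta m_k^2r_k$. Drop the index $k$. By (\ref{theta}), $\|P^{\otimes4}\Theta\|\leq\|MP\|\leq m\sqrt r$, and so $\|P^{\otimes4}\Psi\|\leq(1+C\sqrt\delta)m\sqrt r$.

Set $m'=(1+\delta^{1/4})m$. Since $PMP\preceq mI$, at most $C\sqrt\delta\,r$ eigenvalues of $PBP$ exceed $m'$. Let $P'$ be the projection onto the span of the remaining eigenvectors of $PBP$ in the range of $P$. Then
\[
\|P^{\otimes3}T\|^2-\|P'^{\otimes3}T\|^2\leq3\|M(P-P')\|^2\leq C\sqrt\delta\,m^2r.
\]
Thus, if $\varepsilon$ is small, Lemma \ref{leone} applies to the vectors $P'v_i$, the number $m'$ and the restriction of $Y$, with as small an error as we wish. The resulting vector $x$ lies in the range of $P$, so $\|Mx-mx\|\leq\delta m$, and the assertion follows.
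\end{proof}

\section{\label{ALL}Finding all blocks}

Theorem \ref{thone} has a fixed relative error, which is far too large for Theorem \ref{thmain} when $\|X\|$ is much larger than $D$. We shall move each approximate block to a critical point of $T$, and show that the errors of all these critical points together are bounded by $CD$.

\subsection{Nodes}

Fix a sufficiently small absolute constant $\kappa>0$. For $k\in\mathbb Z$, let $W_k$ be the spectral subspace of $M$ for the interval $[2^{k-1},2^{k+2})$. Call a unit vector $e\in W_k$ a \emph{node} of level $k$ and weight $m=T(e,e,e)$ if
\[
\tfrac34\,2^k\leq m\leq3\cdot2^k,\qquad\|Me-me\|\leq\kappa m,\qquad T_ee-me\perp W_k.
\]
For a node $e$, set $R_e=T_e-mee^*$. Then
\begin{equation}
\|R_e\|^2=\|Me\|^2-m^2\leq3\kappa m^2.\label{rough}
\end{equation}

\begin{lemma}\label{lenode}
There is an absolute constant $\eta>0$ such that if a unit vector $x$ and $m_0>0$ satisfy $T(x,x,x)\geq(1-\eta)m_0$ and $\|Mx-m_0x\|\leq2\eta m_0$, then some node $e$ satisfies $\|e-x\|\leq1/20$.
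\end{lemma}

\begin{proof}
Let $2^k\leq m_0<2^{k+1}$. The component $x'$ of $x$ orthogonal to $W_k$ satisfies $\|x'\|\leq C\eta$ and $\|Mx'\|\leq C\eta m_0$. After replacing $\eta$ by $C\eta$, we may therefore assume that $x\in W_k$. Then
\[
\|T_x-m_0xx^*\|^2=\|Mx\|^2-2m_0T(x,x,x)+m_0^2\leq C\eta m_0^2.
\]
Let $y=x\cos\phi+z\sin\phi$, where $z\in W_k$ is a unit vector orthogonal to $x$ and $|\phi|\leq1/10$. Since $|T(z,z,z)|\leq\|Mz\|\leq4m_0$,
\[
T(y,y,y)\leq m_0\left(\cos^3\phi+4|\phi|^3+C\sqrt\eta\right)\leq m_0\left(1-\phi^2+C\sqrt\eta\right).
\]
So the maximum of $T(y,y,y)$ over this spherical cap is attained at a point $e$ with $|\phi|\leq C\eta^{1/4}$. For small $\eta$ this is an interior point, and hence $T_ee-me\perp W_k$, where $m=T(e,e,e)$. Moreover, $|m-m_0|\leq C\sqrt\eta\,m_0$ and $\|Me-me\|\leq C\eta^{1/4}m_0$. Thus $e$ is a node if $\eta$ is small enough.
\end{proof}

Let $e_1,\dots,e_r$ be a maximal family of nodes such that $\gamma_{jl}=\langle e_j,e_l\rangle$ satisfies $|\gamma_{jl}|\leq1/10$ for $j\neq l$. The family is finite and may be empty. Fix a level for each $e_j$, write $m_j$ for its weight, and set $R_j=R_{e_j}$ and $F=\sum_je_je_j^*$.

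\begin{lemma}\label{lebessel}
$\|F\|_{\op}\leq C$.
\end{lemma}

\begin{proof}
Consider first only the nodes of one level $k$, and let $\Lambda$ be the largest eigenvalue of the Gram matrix $(\gamma_{jl}^2)$ of their squares $e_j\otimes e_j$. For two of these nodes,
\[
m_l\gamma_{jl}=T(e_j,e_l,e_l)=m_j\gamma_{jl}^2+R_j(e_l,e_l).
\]
Since $m_j\leq4m_l$, for $l\neq j$ this gives $|\gamma_{jl}|\leq C|R_j(e_l,e_l)|/m_j$. Hence, by (\ref{rough}), $\sum_{l\neq j}\gamma_{jl}^2\leq C\kappa\Lambda$. Bounding $\Lambda$ by the largest row sum, we get $\Lambda\leq1+C\kappa\Lambda$, and so $\Lambda\leq2$. Thus, for $x\in W_k$,
\[
\sum_j\langle e_j,x\rangle^2=\sum_j\frac{\langle T_x,e_j\otimes e_j\rangle^2}{m_j^2}\leq C4^{-k}\|Mx\|^2\leq C\|x\|^2.
\]
Each positive number lies in three of the intervals $[2^{k-1},2^{k+2})$, so summing over the levels completes the proof.
\end{proof}

We shall use Lemma \ref{lebessel} in the following two forms, valid for any tensors $\xi$ and $\xi_j$:
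\begin{equation}
\sum_j\|\xi(e_j,\cdot)\|^2\leq C\|\xi\|^2,\qquad\Big\|\sum_je_j\otimes\xi_j\Big\|^2\leq C\sum_j\|\xi_j\|^2.\label{bessel}
\end{equation}

\subsection{The total error of the nodes}

\begin{lemma}\label{lesharp}
For $p=2,3,4$,
\begin{equation}
\sum_j\big\|\psi_p(e_j,\cdot)-m_je_j^{\otimes(p-1)}\big\|^2\leq CD^2.\label{slices}
\end{equation}
Moreover,
\begin{equation}
\sum_{j\neq l}m_j^2\gamma_{jl}^2\leq CD^2.\label{orth}
\end{equation}
\end{lemma}

\begin{proof}
Let $e$ be one of our nodes, of level $k$ and weight $m$, and write $R=R_e$. Set
\[
\alpha=\|\Theta(e,e,\cdot,\cdot)-\Theta(\cdot,e,e,\cdot)\|,\qquad\beta=\|\widetilde T(\cdot,\cdot,e)\|.
\]
Permuting the positions of $\Theta$ changes it by at most $2D$, by Lemma \ref{lepolar}. Together with Lemma \ref{lescale} and (\ref{bessel}), this shows that the sum of $\alpha^2+\beta^2$ over all our nodes is at most $CD^2$. We claim that
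\begin{equation}
\|R\|+\|Me-me\|\leq C(\alpha+\beta).\label{local}
\end{equation}

Set $\bar m=\langle e,Me\rangle$, $\sigma=\|Me-\bar me\|$ and $y=Re=T_ee-me$. Then $|\bar m-m|\leq\kappa m$, $\sigma\leq\kappa m$ and $y\perp W_k$. Write $e(a)$, $y(a)$, $R(a,b)$ for coordinates in the basis $(u_a)$. The $a$th coordinate of $\widetilde T(\cdot,e,e)$ is
\[
h(\ell_a,\bar m)\big(me(a)+y(a)\big)+\sum_b\big(h(\ell_a,\ell_b)-h(\ell_a,\bar m)\big)\big(me(a)e(b)+R(a,b)\big)e(b).
\]
On the interval $[2^{k-1},2^{k+2}]$, the first and second derivatives of $h(\ell_a,\cdot)$ are $O(1/m)$ and $O(1/m^2)$, and $\sum_b(\ell_b-\bar m)e(b)^2=0$. So the sums over $b$ form a vector of norm at most
\[
C\sigma^2/m+C\sigma\|R\|/m\leq C\sqrt\kappa\,\sigma.
\]
On the other hand, $|h(\ell,\bar m)|\geq c|\ell-\bar m|/m$ inside this interval, and $|h(\ell,\bar m)|\geq c$ outside its interior. So the first terms form a vector of norm at least $c(\sigma+\|y\|)$. As $\kappa$ is small, we obtain
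\begin{equation}
\sigma+\|y\|\leq C\beta.\label{local1}
\end{equation}

Define the operator $K$ by $K^*x=\Delta^*(x\otimes e)$, and set $\Pi=I-ee^*$. If $x\perp e$, the symmetric part of $x\otimes e$ has norm $\|x\|/\sqrt2$. Hence $\|\Pi K\|_{\op}\leq1/\sqrt2$. By (\ref{theta}) and the definition of $\Theta$,
\[
\Theta(\cdot,e,e,\cdot)=KT_e,\qquad\Theta(e,e,\cdot,\cdot)=\Delta(me+y).
\]
Also $\|T_e-\bar m\Delta e\|\leq\sigma$. Thus, with $\theta=m/\bar m\geq9/10$,
\[
\|(\theta I-K)T_e\|\leq\alpha+C\beta.
\]
Set $R'=\Pi R\Pi$. Since $T_e\Pi=ey^*+R'$, we have
\[
\Pi(\theta I-K)T_e\Pi=\theta R'-\Pi KR'-\Pi Key^*,
\]
and so $(\theta-1/\sqrt2)\|R'\|\leq\alpha+C\beta$. Hence $\|R\|\leq\|R'\|+2\|y\|\leq C(\alpha+\beta)$. Finally, $\|Me\|=\|T_e\|$ differs from $\bar m$ by at most $\sigma$ and from $m$ by at most $\|R\|$. This gives $|\bar m-m|\leq\sigma+\|R\|$ and proves (\ref{local}).

The case $p=3$ of (\ref{slices}) is now immediate. The case $p=2$ follows from (\ref{local}), (\ref{bessel}) and $\|B-M\|\leq D$. For $p=4$, note that $\|m\Delta e-me\otimes e\|\leq\|Me-me\|+\|R\|$. Therefore $\Theta(\cdot,\cdot,\cdot,e)=(\Delta\otimes I)T_e$ is within $C(\alpha+\beta)$ of $me^{\otimes3}$, and it remains to use (\ref{bessel}) and $\|\Psi-\Theta\|\leq D$.

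To prove (\ref{orth}), let $j\neq l$ and $m_j\geq m_l$. Computing $T(e_j,e_j,e_l)$ in two ways gives
\[
m_j\gamma_{jl}+R_j(e_j,e_l)=m_l\gamma_{jl}^2+R_l(e_j,e_j).
\]
Hence $\frac9{10}m_j|\gamma_{jl}|\leq|R_j(e_j,e_l)|+|R_l(e_j,e_j)|$. Square this, sum over the pairs, and apply (\ref{bessel}) and the case $p=3$ of (\ref{slices}).
\end{proof}

Since $Fe_j-e_j=\sum_{l\neq j}\gamma_{jl}e_l$, it follows from (\ref{bessel}) and (\ref{orth}) that
\begin{equation}
\sum_jm_j^2\|Fe_j-e_j\|^2\leq CD^2.\label{Fe}
\end{equation}

\subsection{The remainder}

Set $g_j=V^*e_j\in\mathbb R^n$ and $\rho_p=\psi_p-\sum_jm_je_j^{\otimes p}$.

\begin{lemma}\label{lerem}
We have $\|\rho_2\|\leq CD$ and $\sum_jm_j\|g_j\circ g_j-g_j\|^2\leq CD^2$.
\end{lemma}

\begin{proof}
Expanding the squares and using (\ref{D}) and (\ref{orth}), we find that
\begin{multline}
\|\rho_4\|^2-2\|\rho_3\|^2+\|\rho_2\|^2+2\sum_jm_j\|g_j\circ g_j-g_j\|^2\\
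=D^2+\sum_{j\neq l}m_jm_l(\gamma_{jl}^2-\gamma_{jl})^2\leq CD^2.\label{ident}
\end{multline}
So it suffices to show that $\|\rho_p\|\leq CD$ for $p=2,3$.

Let $Q$ be the spectral projection of $F$ for the interval $[0,1/400]$. By (\ref{slices}), (\ref{orth}) and (\ref{bessel}), we have $\sum_j\|\rho_p(e_j,\cdot)\|^2\leq CD^2$. Since $I-Q\preceq400F$, applying $I-Q$ to any one position of $\rho_p$ gives a tensor of norm at most $CD$. Next, $\|Qe_j\|\leq2\|Fe_j-e_j\|$. So, by (\ref{Fe}) and (\ref{bessel}), applying $Q$ to any one position of $\sum_jm_je_j^{\otimes p}$ also gives a tensor of norm at most $CD$. Consequently,
\begin{equation}
\|Q^{\otimes p}\psi_p-\rho_p\|\leq CD,\qquad\|(I-Q)BQ\|\leq CD.\label{comp}
\end{equation}

Use primes for the objects of Section \ref{TE} built from the vectors $Qv_i$, which span $H'=QH$. Thus $\psi_p'=Q^{\otimes p}\psi_p$, and $\|\psi_p'\|\leq\|X'\|+D'$ for $p=2,3,4$. From (\ref{D}), (\ref{ident}) and (\ref{comp}) we get $D'^2\leq CD(D+\|X'\|+D')$, and hence
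\begin{equation}
D'^2\leq CD(D+\|X'\|).\label{Dprime}
\end{equation}
Define $Y:H'\to H$ by $Yx=Mx-M'x$. By Lemma \ref{lepolar}, applied to both $X$ and $X'$, and by (\ref{comp}),
\[
\|Y\|\leq\|M-B\|+\|(I-Q)BQ\|+\|B'-M'\|\leq CD+D'.
\]

Take $\eta$ from Lemma \ref{lenode} and the corresponding $\varepsilon$ from Theorem \ref{thone}. Suppose that $\|X'\|>C_0D$, where $C_0$ is a sufficiently large absolute constant. Then $D'$ and $\|Y\|$ are at most $\varepsilon\|X'\|$, and Theorem \ref{thone} gives a unit vector $x\in H'$ and $m>0$ with
\[
T(x,x,x)=T'(x,x,x)\geq(1-\eta)m,\qquad\|Mx-mx\|\leq2\eta m.
\]
By Lemma \ref{lenode}, there is a node $e$ with $\|e-x\|\leq1/20$. But $\langle x,Fx\rangle\leq1/400$, so $|\langle e,e_j\rangle|\leq1/10$ for every $j$. This contradicts the maximality of our family.

Therefore $\|X'\|\leq C_0D$. Now (\ref{Dprime}) gives $D'\leq CD$, and (\ref{comp}) gives $\|\rho_p\|\leq CD$, as required.
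\end{proof}

\subsection{Rounding}

\begin{proof}[Proof of Theorem \ref{thmain}]
Set $S_j=\{i:g_j(i)>1/2\}$. By Lemma \ref{lebessel}, an index $i$ belongs to at most $4\sum_j\langle e_j,v_i\rangle^2\leq Cx_{ii}$ of these sets.

First we compare $X$ with $\sum_jg_jg_j^*=V^*FV$. Using Lemma \ref{lerem}, (\ref{Fe}) and (\ref{bessel}), we find that
\begin{multline*}
\|V^*(I-F)V\|\leq\|(I-F)B\|\\
\leq\|(I-F)\rho_2\|+\Big\|\sum_jm_j(e_j-Fe_j)e_j^*\Big\|\leq CD.
\end{multline*}

Next, $\langle g_j,g_l\rangle=\psi_2(e_j,e_l)$ and $|S_j\cap S_l|\leq16\,\psi_4(e_j,e_j,e_l,e_l)$. So (\ref{slices}), (\ref{orth}) and (\ref{bessel}) imply that
\begin{equation}
\sum_{j\neq l}\left(\langle g_j,g_l\rangle^2+|S_j\cap S_l|^2\right)\leq CD^2.\label{cross}
\end{equation}
Since $\langle g_jg_j^*,J_{S_l}\rangle\geq0$, expanding the square gives
\[
\Big\|\sum_j(g_jg_j^*-J_{S_j})\Big\|^2\leq\sum_j\|g_jg_j^*-J_{S_j}\|^2+CD^2.
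\]
We have $\|\one_{S_j}\|\leq2\|g_j\|$ and $\|g_j-\one_{S_j}\|\leq2\|g_j\circ g_j-g_j\|$. If $\|g_j\|^2\leq2m_j$, it follows that
\[
\|g_jg_j^*-J_{S_j}\|^2\leq Cm_j\|g_j\circ g_j-g_j\|^2.
\]
Otherwise $\|g_j\|^2\leq2(\|g_j\|^2-m_j)\leq2\|Be_j-m_je_j\|$, and so
\[
\|g_jg_j^*-J_{S_j}\|^2\leq C\|g_j\|^4\leq C\|Be_j-m_je_j\|^2.
\]
By Lemma \ref{lerem} and (\ref{slices}), the sum over $j$ is at most $CD^2$. Thus $\|X-\sum_jJ_{S_j}\|\leq CD$, and together with (\ref{cross}) this completes the proof.
\end{proof}

\section{\label{GR}Bounds on $b(G)$}

The lower bound in (\ref{main1}) holds because $\sum_jJ_{S_j}$ is positive semidefinite, and the squared distance from $A$ to the positive semidefinite cone is $\sum_{\mu_k<0}\mu_k^2$. The upper bound is part of the following theorem, which also shows that the orders of the sets are approximately the eigenvalues of $G$.

\begin{theorem}\label{thgraph}
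Every graph $G$ has vertex sets $S_1,\dots,S_r$, with at most $C|\mu_n|$ of them containing any one vertex, such that
\[
\Big\|A-\sum_jJ_{S_j}\Big\|^2+\sum_{j\neq l}|S_j\cap S_l|^2\leq Cq(G).
\]
If $|S_1|\geq|S_2|\geq\cdots$ and $S_k=\varnothing$ for $k>r$, then also
\[
\sum_{k=1}^n\left(\mu_k-|S_k|\right)^2\leq Cq(G).
\]
\end{theorem}

\begin{proof}
Write $A=X-E$, where $X$ and $E$ are the positive and negative parts of $A$. Then $x_{ii}=E_{ii}\leq|\mu_n|$, and, since $A\circ A=A$,
\[
X\circ X-X=(2A-J_{[n]})\circ E+E\circ E.
\]
The first term has norm $\|E\|$. For the second,
\[
\sum_{i,j}E_{ij}^4\leq\sum_i\left((E^2)_{ii}\right)^2\leq\|E^2\|^2=\sum_{\mu_k<0}\mu_k^4.
\]
Hence $\|X\circ X-X\|^2\leq2q(G)$. As $\|A-X\|^2\leq q(G)$, the first assertion follows from Theorem \ref{thmain}.

Let $N$ be the matrix with columns $\one_{S_j}$. Then $NN^*=\sum_jJ_{S_j}$ has the same nonzero eigenvalues as $N^*N=(|S_j\cap S_l|)$. The second assertion follows by applying the Hoffman--Wielandt inequality to $A$ and $NN^*$, and then to $N^*N$ and its diagonal.
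\end{proof}

If $\mu_n\geq-\lambda$ and $\lambda\geq1$, then $q(G)\leq2\lambda^4n$. Every pair of vertices whose number of common sets differs from its entry in $A$ contributes at least $2$ to $\|A-\sum_jJ_{S_j}\|^2$. This proves the statement following (\ref{main1}).

\subsection{Disjoint unions of cliques}

\begin{corollary}\label{corcl}
Every graph $G$ of order $n$ differs from some disjoint union of cliques in at most $Cn\sqrt{q(G)}$ edges.
\end{corollary}

\begin{proof}
We may assume that $q(G)\leq n^2$. Take the sets of Theorem \ref{thgraph} in order of decreasing size, and let $G'$ join two vertices whenever some set contains both. Then $G'$ differs from $G$ in at most $Cq(G)\leq Cn\sqrt{q(G)}$ edges. Let $O$ be the matrix $(|S_j\cap S_l|)$ with its diagonal replaced by zeros, and set $\omega=\|O\|\leq C\sqrt{q(G)}$. Call $S_j$ \emph{large} if $|S_j|>2\omega$, and \emph{small} otherwise.

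Let $\Sigma=\sum|S_j|^2$ and $y=\sum|S_j|\one_{S_j}$, both sums being over the small sets. The entries of $y$ add up to $\Sigma$, and $\|y\|^2\leq2\omega\Sigma+\omega\Sigma$. By the Cauchy--Schwarz inequality, $\Sigma\leq3n\omega$.

Suppose that there are $t$ large sets, of total size $\Sigma'$, and that the vertex $i$ lies in $k_i$ of them. Then $\sum_ik_i(k_i-1)\leq t\omega\leq\Sigma'/2$. Hence $\Sigma'=\sum_ik_i\leq n+\Sigma'/2$, that is, $\Sigma'\leq2n$.

Now form a clique on $S_l\setminus\bigcup_{j<l}S_j$ for every large $S_l$, and leave the other vertices isolated. This is a subgraph of $G'$. The number of edges of $G'$ that it misses is at most
\[
\Sigma+\sum_{j<l\leq t}|S_l|\,|S_j\cap S_l|\leq\Sigma+\omega\Big(\sum_{j<l\leq t}|S_j|\,|S_l|\Big)^{1/2}\leq\Sigma+\omega\Sigma'\leq5n\omega,
\]
completing the proof.
\end{proof}

\subsection{Tightness of inequalities (\ref{main1}) and (\ref{main2})}

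Let $t\geq1$, $d=4^t$ and $\alpha=1/(2^t+1)$. De Caen \cite{deC} constructed $n=d^2/2$ unit vectors in dimension less than $3d/2$ whose pairwise inner products are $\pm\alpha$. His construction is also the extremal example in \cite{RST,JMTZ}. Let $G_t$ join two vectors when their inner product is $\alpha$. The Gram matrix
\[
(1+\alpha)I+2\alpha A-\alpha J_{[n]}
\]
is positive semidefinite. Hence $\mu_n\geq-\lambda$, where $\lambda=2^{t-1}+1$, and the number of edges satisfies $2e(G_t)\geq n^2/2-\lambda n\geq n^2/4$.

Let $S$ be a vertex set containing $f(S)$ ordered pairs of distinct nonadjacent vertices. Subtract $\alpha$ from every entry of its Gram matrix. The result has rank at most $2d$, trace $(1-\alpha)|S|$, and squared norm $(1-\alpha)^2|S|+4\alpha^2f(S)$. The squared trace is at most the rank times the squared norm, and so
\[
|S|^2\leq2d|S|+8f(S).
\]
Take a family attaining $b=b(G_t)$. The nonadjacent pairs give $\sum_jf(S_j)\leq b$, and the diagonal gives $\sum_j|S_j|\leq\sqrt{nb}$. Therefore
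\[
\frac{n^2}4\leq2e(G_t)\leq b+\sum_j|S_j|^2\leq9b+2d\sqrt{nb}=9b+2n\sqrt{2b},
\]
implying that $b(G_t)\geq cn^2\geq c\lambda^4n$. By restricting a family to each copy, we see that a disjoint union of copies of $G_t$ of any order $n$ also satisfies $b(G)\geq c\lambda^4n$. Thus the bound $C\lambda^4n$ is tight, and $\mu_k^4$ in the definition of $q(G)$ cannot be replaced by a function of smaller order. Complete graphs show that the lower bound in (\ref{main1}) is tight up to a constant factor as well.

The bound $C\lambda^2n^{3/2}$ given by Corollary \ref{corcl} is tight at both ends of the range $2\leq\lambda\leq Cn^{1/4}$. For large $t$, the graph $G_t$ needs $cn^2$ changes, since $b(G_t)\geq cn^2$. The line graph of $K_{p,p}$ has $n=p^2$ and $\mu_n=-2$. It contains $n(p-1)^2$ induced paths on three vertices, and each pair of vertices lies in at most $2(p-1)$ of them, so it needs $cn^{3/2}$ changes. We do not know the correct order in between.

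Theorem \ref{thgraph} bounds the total error, whereas the theorems of \cite{Hof,KKY} bound the error at every vertex, with much larger constants. Our proof does not give a local bound of the optimal order, and we leave the following strengthening open.

\begin{conjecture}
If $\mu_n\geq-\lambda$, where $\lambda\geq1$, then there are vertex sets $S_j$, with at most $C\lambda$ through each vertex, such that $\|A-\sum_jJ_{S_j}\|_{\op}\leq C\lambda^4$.
\end{conjecture}

\end{document}
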